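\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\def\e{\varepsilon}
\def\R{\mathbb{R}}
\def\C{\mathcal{C}}
\def\W{\mathcal{W}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Two-phase Stefan problem: regularization after the waiting time for arbitrary Lipschitz initial data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-phase Stefan problem near an initial interface which is a Lipschitz graph, with no restriction on the Lipschitz constant and no nondegeneracy assumption. For a short time the free boundary stays a Lipschitz graph. Each of its points is at rest until a waiting time, and is a classical $C^{1,\gamma}$ point afterwards. The waiting time vanishes for all nonzero data with Lipschitz constant at most $L$ if and only if $L\le 1/\sqrt{n-1}$. Below this constant we prove the scale-invariant estimates that Choi and Kim obtained for small $L$.
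\end{abstract}

\section{Introduction}

Consider a temperature $u(x,t)$, $x\in\R^n$, $n\ge2$, which formally solves
$$
\left\{\begin{array}{ll}
u_t-\Delta u=0 &\hbox{in the liquid and in the solid},\\[2pt]
u=0,\quad V=|Du^+|-|Du^-| &\hbox{on the free boundary }\Gamma,\\[2pt]
u(\cdot,0)=u_0.
\end{array}\right.\leqno(ST2)
$$
Here $u^\pm=\max(\pm u,0)$ and $V$ is the outward normal velocity of the liquid. By a \emph{solution} we mean a bounded continuous function $u$, together with a $\{0,1\}$-valued function $\chi$ that is continuous in time with values in $L^1_{loc}$, such that
\begin{equation}\label{weak}
\partial_t(u+\chi)=\Delta u\ \hbox{ in distributions},\qquad \chi=1\hbox{ on }\{u>0\},\qquad \chi=0\hbox{ on }\{u<0\}.
\end{equation}
The weak solution of a Cauchy--Dirichlet problem with continuous data and no initial mushy region has these properties (\cite{F}, \cite{CE}, \cite{GZ}). When $|\{u_0=0\}|=0$ it is also the viscosity solution \cite{KP}. We allow one of $u^\pm$ to vanish identically.

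Athanasopoulos, Caffarelli and Salsa \cite{ACS1}--\cite{ACS3} proved that a free boundary which is Lipschitz in space and time is $C^1$ if the two heat fluxes do not degenerate together, and that flat free boundaries are $C^1$. They also showed that a corner can persist when both fluxes vanish. Koch \cite{Ko} proved that classical solutions are smooth. A perturbative $C^{1,\alpha}$ theory for one phase is given in \cite{DFS}. The corresponding linearized two-phase problem, for comparable nonzero fluxes, is treated in \cite{FGJ}.

With one phase, much is known under assumptions on the initial data only. See \cite{CJK} and \cite{CK1} for small Lipschitz constants, and \cite{KLV} and \cite{CK3} for waiting times. Alazard and Koch \cite{AK} describe the alternative between waiting and smoothing for the Hele-Shaw flow, using Caffarelli's theory of the obstacle problem \cite{C1}. The reduction to an obstacle problem needs a front that moves in one direction. For two phases the closest result is due to Choi and Kim. Suppose that the liquid lies above the initial interface $\Gamma_0$, and for $x_0\in\Gamma_0$ put
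$$
t(x_0,r):=\frac{r^2}{\max[u_0^+(x_0+re_n),\,u_0^-(x_0-re_n)]}.
$$

\begin{theorem}[\cite{CK2}]\label{thm:ck}
Suppose that the initial data are star-shaped, that $\Gamma_0$ has a sufficiently small Lipschitz constant, that $\Delta u_0$ is bounded in each phase, and that $|Du_0|$ is bounded below by a suitable small power of the distance to $\Gamma_0$. Then for small $r$ the free boundary is Lipschitz in space and time in $B_{2r}(x_0)\times[t(x_0,r)/2,t(x_0,r)]$. There $|Du^\pm|\sim u_0^\pm(x_0\pm re_n)/r$ holds for the dominant phase, and for both phases if they are balanced.
\end{theorem}

The same paper has a local version, again for small Lipschitz constants, in which $u_0$ is harmonic in each phase. Our purpose is to treat every Lipschitz constant and to remove the structural assumptions on $u_0$.

Fix arbitrary $L,M\ge1$ or $0<L<1\le M$, and $0<\sigma\le1$. Let $K\subset\R^{n-1}$ be a compact convex subset of $\{|p|\le L\}$, and let $K_\delta$ be its closed $\delta$-neighborhood. We consider solutions in $U_2\times[0,1]$, where
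$$U_r=\{|x'|<r,\ |x_n-f_0(x')|<r\},$$
under the following conditions.
\begin{itemize}
\item[(I-a)] $\chi(\cdot,0)$ is the indicator of $\{x_n>f_0(x')\}$, where $f_0:\R^{n-1}\to\R$ is Lipschitz, $f_0(0)=0$ and $Df_0\in K$ a.e.
\item[(I-b)] $|u|\le M$ and $|u_0(x)|\le M|x_n-f_0(x')|^\sigma$.
\end{itemize}
Constants that depend only on $n,L,M,\sigma$ are called \emph{universal}. If $\Gamma$ is a graph $x_n=f(x',t)$, we call $(x',t)$ \emph{regular} if the following holds nearby: $f$ is $C^{1,\gamma}$ in space and time, $Du^\pm$ are H\"older continuous up to $\Gamma$, the law $V=|Du^+|-|Du^-|$ holds pointwise, and $|Du^+|+|Du^-|>0$ on $\Gamma$.

\begin{theorem}[Main Theorem]\label{thm:main}
Assume (I-a) and (I-b). There are universal $T,\gamma,C>0$ such that:
\begin{itemize}
\item[(a)] In $U_1\times[0,T]$, $\chi$ is the indicator of $\{x_n>f(x',t)\}$, where $f$ is continuous, Lipschitz in $x'$, and $Df(\cdot,t)\in K_{Ct^\gamma}$ a.e.
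\item[(b)] For each $|x'|<1$ there is $t_*(x')\in[0,T]$ such that
$$f(x',t)=f_0(x')\quad\hbox{for }0\le t\le t_*(x'),$$
and a point $(x',t)$ with $0<t<T$ is regular if and only if $t>t_*(x')$.
\item[(c)] If $u_0\not\equiv0$ in $U_1$, then $t_*=0$ almost everywhere.
\end{itemize}
\end{theorem}

Thus no new singularity forms, and a point is regular as soon as it has moved. We next determine when there is no waiting at all. Let
$$h_K(z')=\max_{p\in K}p\cdot z',\qquad \C_K=\{z_n>h_K(z')\},$$
and let $\alpha(K)$ be the degree of the positive homogeneous harmonic function in $\C_K$ that vanishes on $\partial\C_K$. For $K=\{|p|\le L\}$, the polynomial $(n-1)z_n^2-|z'|^2$ shows that
$$\alpha(K)\le2\iff L\le1/\sqrt{n-1}.$$

\begin{theorem}\label{thm:sharp}
If $\alpha(K)\le2$ and $u_0\not\equiv0$ in $U_1$, then $t_*\equiv0$. If $\alpha(K)>2$, there is a solution satisfying (I-a) and (I-b), with $u_0\ge0$ and $u_0\not\equiv0$ in $U_1$, whose free boundary keeps a corner for a positive time.
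\end{theorem}

To express the estimates through $u_0$ alone we need one more condition. Let $H_0^\pm$ be the positive harmonic functions in $\{\pm(x_n-f_0)>0\}$ that vanish on the graph, with $H_0^\pm(\pm e_n)=1$.
\begin{itemize}
\item[(I-c)] There are $a_\pm\in[0,1]$, not both zero, with $M^{-1}a_\pm H_0^\pm\le u_0^\pm\le Ma_\pm H_0^\pm$ and $u^\pm\le Ma_\pm$.
\end{itemize}

\begin{theorem}\label{thm:est}
Assume (I-a)--(I-c) and $\alpha(K)<2$. There are $r_1,T_1,C_0>0$ such that the following holds. Let $x_0\in\Gamma_0\cap U_1$, $r\le r_1$ and $\tau:=t(x_0,r)\le T_1$. Then for $\tau/2\le t\le\tau$ and $x',y'\in B'_{2r}(x_0')$,
$$
|f(x',t)-f_0(x_0')|\le C_0r,\qquad |Df(x',t)-Df(y',t)|\le C_0(|x'-y'|/r)^\gamma .
$$
For the same $t$, in each phase within $\{|x'-x_0'|<2r,\ |x_n-f_0(x_0')|<2C_0r\}$,
$$|Du^\pm|\sim u_0^\pm(x_0\pm re_n)/r .$$
All constants depend only on $n,L,M,\sigma,K$, and not on $a_\pm$.
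\end{theorem}

\begin{remark}
1. The data of Theorem~\ref{thm:ck} are comparable to harmonic functions near $\Gamma_0$, so (I-c) holds for them after localization and parabolic dilation. If one phase exceeds the other by a large factor, Theorem~\ref{thm:est} gives $|V|\sim r/\tau$, as in \cite{CK2}.

2. The proof of Theorem~\ref{thm:main}(b) applies to any solution whose free boundary is a uniformly Lipschitz graph in space during a time interval. A point that is not regular has been at rest since the beginning of that interval. This replaces the nondegeneracy hypothesis of \cite{ACS2}.

3. The example in Theorem~\ref{thm:sharp} has one trivial phase. If neither $u_0^+$ nor $u_0^-$ vanishes identically in $U_1$, the proof gives $t_*\equiv0$ for $L$ slightly larger than $1/\sqrt{n-1}$. We do not determine the best constant in this smaller class.
\end{remark}

The proof measures time by a clock, one for each length scale, that runs at the speed of the total heat flux. Two facts replace the obstacle problem. First, the time integral of $u$ (Duvaut's transform \cite{Du}) has bounded Laplacian and is almost monotone in $x_n$. Hence, once the clock at one scale has run long enough, the clocks at smaller scales run faster. Second, the $L^1$ contraction between $u$ and its translates gives an energy inequality for the slope of the level sets, with a dissipation that acts at the rate of the clock. Global Lyapunov functionals for the slope were derived from $L^1$ contraction in \cite{AK}, for one phase. We also use the scheme of improving $\e$-monotonicity from \cite{C3}, a logarithmic estimate in the manner of \cite{DB}, and the treatment of tails for nonlocal equations in \cite{S}.

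Section 2 collects the tools. Section 3 proves Theorem~\ref{thm:main}(a). Section 4 introduces the clock and the energy inequality, and Section 5 completes the proof of the Main Theorem. Theorems~\ref{thm:sharp} and~\ref{thm:est} are proved in Section 6.

\section{Notation and preliminary lemmas}

\noindent$\bullet$ $B'_r$ is a ball in $\R^{n-1}$, and $Q_r(x,t)=B_r(x)\times(t-r^2,t]$.

\noindent$\bullet$ $C,A$ are large and $c,\theta$ are small positive universal constants. They may change from line to line.

\noindent$\bullet$ $F:\R^{n-1}\to\R$ is an $(L+1)$-Lipschitz function and $d(x)=x_n-F(x')$. We call $|d(x)|$ the \emph{depth} of $x$.

\noindent$\bullet$ $H^\pm$ is the positive harmonic function in $\{\pm d>0\}$ that vanishes on the graph, extended by zero. It is unique up to a factor. We state results for $H=H^+$, and put $H_r(y)=H(y+re_n)$ for $y$ on the graph.

\noindent$\bullet$ The \emph{slope} of a function $v$ is $w_v=-D_{x'}v/\partial_nv$. We write $w_H$ for $w_{H^+}$ above the graph and for $w_{H^-}$ below it.

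\medskip
We often use the \emph{growth lemma}: if $v\ge0$ is subcaloric in $Q_r(x,t)$ and vanishes on some $Q_{cr}(z,t)\subset Q_r(x,t)$, then $\sup_{Q_{c'r}}v\le(1-c')\sup_{Q_r}v$ with $c'=c'(c,n)>0$. The next two lemmas are known.

\begin{lemma}[\cite{JK}, \cite{C2}, \cite{D}]\label{lem:H}
Let $y$ lie on the graph and let $s\le r$.
\begin{itemize}
\item[(a)] $|DH|\sim\partial_nH\sim H/d$, $\ \sup_{B_r(y)}H\le CH_r(y)$, and $c(s/r)^A\le H_s(y)/H_r(y)\le C(s/r)^\theta$. If $DF\in K$ in $B'_{2r}(y')$, one can take $A=\alpha(K)$.
\item[(b)] $DH$ has nontangential limits $P(x')(-DF(x'),1)$ a.e. The mean of $P$ over $B'_r(y')$ is comparable to $H_r(y)/r$, and $P$ satisfies a reverse H\"older inequality with exponent larger than $2$. In particular $P$ and $P^2$ are $A_\infty$ weights.
\end{itemize}
\end{lemma}

\begin{lemma}[Boundary Harnack principle, \cite{FGS}, \cite{FSY}]\label{lem:BH}
Let $z$ be caloric in $Q_r(y,t)\cap\{d>0\}$, with $|z|\le1$ and $z=0$ on $\{d=0\}$. There is a number $a$ with $|a|H_r(y)\le C$ such that
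$$|z-aH|\le C(s/r)^\theta H/H_r(y)\quad\hbox{in }Q_s(y,t)\cap\{d>0\},\qquad s\le r/2 .$$
If $z\ge0$ and $\sup_{Q_{2r/3}}z\ge\kappa$, then $aH_r(y)\ge c(\kappa)>0$.
\end{lemma}

We first express the slope of $H$ as an average of the slope of the graph.

\begin{lemma}\label{lem:pi}
(a) For $x$ of depth $s$ there is a probability measure $\pi_x$ on $\R^{n-1}$ with $w_H(x)=\int DF\,d\pi_x$. If $\rho\ge s$ and $E\subset\{y':\rho\le s+|y'-x'|\le2\rho\}$, then
\begin{equation}\label{pi}
c\,\frac s\rho\Big(\frac{|E|}{\rho^{n-1}}\Big)^A\le\pi_x(E)\le C\,\frac s\rho\Big(\frac{|E|}{\rho^{n-1}}\Big)^\theta .
\end{equation}
(b) Let $0<\e<1/2$. For all $x'\in B'_r(y')$ outside a set of measure $\e r^{n-1}$,
$$\partial_nH(x',F(x')+s)\ge c\,\e^AH_r(y)/r\quad\hbox{for all }0<s\le r.$$
\end{lemma}

\begin{proof}
(a) For $e$ close to $e_n$, $\partial_eH$ is a positive harmonic function. By Lemma~\ref{lem:H} its nontangential maximal function is locally in $L^2(dx')$, hence locally integrable for the harmonic measure $\omega_x$. So $\partial_eH$ is the Poisson integral of its boundary values plus a multiple of $H$. The multiple is zero because $|DH|\le CH/d$. The formula follows with $d\pi_x=P\,d\omega_x/\partial_nH(x)$.

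Compare the Green function with $H$ in each variable, by the boundary Harnack principle. On the set in question this gives $d\omega_x/dy'\sim P(y')\rho^{2-n}H(x)/H_\rho(y)^2$. Hence
$$\frac{d\pi_x}{dy'}\sim\frac s{\rho^n}\Big(\frac{\rho P(y')}{H_\rho(y)}\Big)^2 ,$$
and \eqref{pi} is the $A_\infty$ property of $P^2$.

(b) The left side is comparable to the mean of $P$ over $B'_s(x')$. Consider the points $x'$ for which one of these means is less than $\lambda H_r(y)/r$. By Vitali's lemma and doubling, they carry at most a fraction $C\lambda$ of the $P$-mass of $B'_r(y')$. Since $P\in A_\infty$, their measure is at most $C\lambda^\theta r^{n-1}$.
\end{proof}

The next lemma says that a phase is either extremely small or close to a multiple of $H$. This is why we need no lower bound on $u_0$.

\begin{lemma}\label{lem:alt}
Let $0<b<1/2$ and $N\ge1$. There are $\theta=\theta(n,L,b)$ and constants $C,\rho_0$, depending also on $N$ and $M$, with the following property. Let $0\le s_0\le\rho\le\rho_0$, let $y$ lie on the graph, and let $0\le v\le M$ be continuous and subcaloric in $Q_{\rho^{1-b}}(y,t)$. Suppose that, for $s_0\le s\le\rho^{1-b}$, $v$ is caloric in $Q_s\cap\{d>s^{1+b}\}$ and zero in $Q_s\cap\{d<-s^{1+b}\}$.

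Then either $v\le\rho^N$ in $Q_{\rho^{1-b/2}}$, or there is $a>0$ with
\begin{equation}\label{expand}
\sup_{Q_s}|v-aH|\le Cs^\theta aH_s(y)\qquad\hbox{for }s_0\le s\le\rho^{1-b/4}.
\end{equation}
In the second case, at the points $(y+se_n,t)$ with $s_0\le s\le\frac12\rho^{1-b/4}$,
\begin{equation}\label{slope}
v\sim aH,\qquad\partial_nv\sim a\,\partial_nH,\qquad|w_v-w_H|\le Cs^\theta .
\end{equation}
\end{lemma}

\begin{proof}
1. Let $M(s)=\sup_{Q_s}v$ and $\kappa=2^{-4N/b}$. If $M(s/2)\le\kappa M(s)$ for all $s\in[\rho^{1-b/2},\rho^{1-b}]$, then $M(\rho^{1-b/2})\le C\rho^{2N}$ and the first alternative holds. Otherwise fix $r$ in this range with $M(r/2)>\kappa M(r)$.

2. Let $v_s$ be the caloric function in $Q_{0.9s}\cap\{d>s^{1+b}\}$ that is zero on $\{d=s^{1+b}\}$ and equals $v$ on the rest of the parabolic boundary. Extend it by zero. By the growth lemma, $v\le Cs^{\theta_1}M(s)$ in $Q_{0.9s}\cap\{d\le s^{1+b}\}$, with $\theta_1=\theta_1(n,L,b)>0$. Hence, in $Q_{0.9s}$,
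$$0\le v-v_s\le Cs^{\theta_1}M(s),\qquad 0\le H-H(\cdot-s^{1+b}e_n)\le Cs^{\theta_1}H_s(y).$$
Given a number $a_s$, put $E_s=\sup_{Q_s}|v-a_sH|/H_s(y)$. Apply Lemma~\ref{lem:BH} to $v_s-a_sH(\cdot-s^{1+b}e_n)$ above the shifted graph. For $\lambda\le1/4$ we get a number $a_{\lambda s}$ with
$$
|a_{\lambda s}-a_s|\le CE_s+Cs^{\theta_1}|a_s|,\qquad E_{\lambda s}\le C\lambda^{\theta_1}E_s+C_\lambda s^{\theta_1}(|a_s|+E_s).
$$

3. Start at $s=r$ with $a_r=0$. The last assertion of Lemma~\ref{lem:BH} gives $a_{\lambda r}\ge c(\kappa)E_r$. So a first step with small $\lambda=\lambda(\kappa)$ makes $E/a$ as small as we wish, provided $\rho_0$ is small.

Continue with a fixed $\lambda$ such that $C\lambda^{\theta_1}\le1/4$. By induction the $a_s$ stay within a factor $2$ of each other, and $E_s\le C(s/r)^{\theta_2}a_s$ with $\theta_2=\theta_2(n,L,b)$. Let $a$ be the last of the $a_s$, or their limit if $s_0=0$. For $s\le\rho^{1-b/4}$ we have $s/r\le s^{b/4}$, and \eqref{expand} follows. Interior estimates for $v-aH$ and Lemma~\ref{lem:H}(a) give \eqref{slope}.
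\end{proof}

We end with two standard properties of solutions.

\begin{lemma}\label{lem:speed}
Suppose that $\chi(\cdot,t_1)=0$ in $B_r(x)$, that $u\le\mu$ in $B_r(x)\times[t_1,t_2]$ with $\mu>0$, and that $\mu(t_2-t_1)\le c_nr^2$. Then $\chi=0$ in $B_{r/2}(x)\times[t_1,t_2]$. The same holds with the phases exchanged.
\end{lemma}

\begin{proof}
Let $R(t)=3r/4-C_n\mu(t-t_1)/r$. Let $\phi(\cdot,t)$ be zero in $B_{R(t)}(x)$, equal to $\mu$ on $\partial B_r(x)$, and harmonic in between. Then $\phi_t\ge0$ and $|D\phi|\le C_n\mu/r$. So $\phi$ is a supersolution, and the comparison principle applies.
\end{proof}

\begin{lemma}[Kato's inequality]\label{lem:kato}
For bounded countable sets $Z_1,Z_2\subset\R^n$ put
$$W=\sup_{z_i\in Z_i}\big(u(\cdot+z_1)-u(\cdot+z_2)\big)^+,\qquad J=\sup_{z_i\in Z_i}\big(\chi(\cdot+z_1)-\chi(\cdot+z_2)\big)^+ .$$
For smooth $\Psi\ge0$, compactly supported in $x$ where $W$ and $J$ are defined, and for all $t_1<t_2$,
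$$\Big[\int(W+J)\Psi\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int(W+J)\Psi_t+W\Delta\Psi .$$
\end{lemma}

\begin{proof}
By monotone convergence we may take the $Z_i$ finite. Suppose first that $u$ is smooth and that $\chi$ is a smooth increasing function of $u$. Then $W$ and $W+J$ are maxima of finitely many smooth functions, attained at the same index. Hence $\partial_t(W+J)\le\Delta W$.

By uniqueness for the Cauchy--Dirichlet problem, a solution is locally a limit of such regularized solutions \cite{F}. The temperatures converge strongly. The functions $\chi$ converge weakly, and hence strongly, because they take values in $[0,1]$ and their limit takes values in $\{0,1\}$. Continuity in $L^1_{loc}$ gives the inequality for all $t_1,t_2$.
\end{proof}

\section{Properties of solutions with Lipschitz initial data}

From now on $N=2n+6+\alpha(\{|p|\le L+1\})$.

\begin{proposition}\label{prop:lip}
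Theorem~\ref{thm:main}(a) holds, even for $|x'|<5/4$. Moreover there is a universal $\beta>0$ with
\begin{equation}\label{holder}
|u(x,t)|\le C|x_n-f(x',t)|^\beta,\qquad|f(x',t)-f(x',t')|\le C|t-t'|^{1/(2-\beta)} .
\end{equation}
\end{proposition}

Let $K'$ be a compact convex set with $K\subset K'\subset\{|p|\le L+1\}$, and let $1\le R\le3/2$. We say that $\mathcal P(\e,K',R)$ holds if for each $t\in[0,T]$ there is a Lipschitz function $F_t$, with $DF_t\in K'$, such that in $\{|x'|<R,\ |x_n-f_0|<1\}$
$$\chi(\cdot,t)=1\hbox{ a.e. on }\{x_n>F_t+\e\},\qquad\chi(\cdot,t)=0\hbox{ a.e. on }\{x_n<F_t-\e\}.$$
By Lemma~\ref{lem:speed}, $\mathcal P(\e_0,K,3/2)$ holds with $F_t=f_0$ if $T\le c\e_0^2$. We take $\e_0$ small, so that all the graphs below stay close to $\Gamma_0$.

\begin{lemma}\label{lem:step}
There is a universal $\gamma>0$ such that, for small $\e$ and $\delta=\e^\gamma$, $\mathcal P(\e,K',R)$ implies $\mathcal P(\e/2,K'_\delta,R-\delta)$.
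\end{lemma}

\begin{proof}
We work over $B'_{R-\delta/4}$ and write $d=x_n-F_t(x')$.

1. \emph{Size of $u$ and speed of the graph.} Lemma~\ref{lem:speed} with $\mu=M$ gives $|F_t-F_{t'}|\le C(\e+|t-t'|^{1/2})$ for $|t-t'|\le c\delta^2$. Let $y$ lie on the graph of $F_t$ and let $C\e\le s\le c\delta$. If $s^2\le t$, the growth lemma applies to $u^\pm$ in $Q_s(y,t)$. If $s^2>t$, then $y$ is within $Cs$ of $\Gamma_0$, and by (I-b) it applies to $(u^\pm-Cs^\sigma)^+$, extended by zero to negative times. In both cases
$$\sup_{Q_{cs}}u^\pm\le(1-c)\sup_{Q_s}u^\pm+Cs^\sigma .$$
Hence $\sup_{Q_s}|u|\le C(s/\delta)^\theta$. If $\gamma\le1/4$, we obtain a universal $\beta>0$, independent of $\gamma$, such that $|u|\le\e^\beta$ for $|d|\le\e^{1/2}$. Now use Lemma~\ref{lem:speed} with $\mu=\e^\beta$, on balls of radius comparable to $\e$. It gives
\begin{gather}
|F_t-F_{t'}|\le C\e\quad\hbox{for }|t-t'|\le\e^{2-\beta},\label{frozen}\\
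\chi(\cdot,t)=\chi(\cdot,0)\ \hbox{ on }\{|x_n-f_0|>\e/10\}\quad\hbox{for }t\le t_1:=\e^{2-\beta/2}.\label{early}
\end{gather}
By \eqref{early} the conclusion holds for $t\le t_1$, with the graph $f_0$.

2. \emph{Monotonicity in a layer.} Let $b=\beta/10$, and define $\rho$ by $\rho^{1+b}=C_1\e$ with $C_1$ large. Then $\rho^{2-2b}\le t_1/2$. By \eqref{frozen}, Lemma~\ref{lem:alt} applies to $u^\pm$ at each time $t\ge t_1/2$, with $F=F_t$ and $s_0=\rho$. Take $\gamma=\min(b,\theta)/4$, with $\theta$ from that lemma. By Lemma~\ref{lem:pi}, $w_H\in K'$. So at each point with $\rho\le|d|\le10\rho$, either $|Du|\le C\rho^{N-1}$, or $\partial_nu>0$ and $w_u\in K'_\delta$. In both cases
\begin{equation}\label{layer}
z\cdot Du\ge-C\rho^{N-1}|z|\qquad\hbox{for }z\in\C_{K'_\delta}.
\end{equation}

3. \emph{Comparison with translates.} Let $z$ satisfy
\begin{equation}\label{z}
z_n>h_{K'_\delta}(z')+\e,\qquad|z|\le C\e/\delta .
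\end{equation}
Note that $|z|\ll\rho$. In Lemma~\ref{lem:kato} take $Z_1$ dense in $B_{c\e}(0)$ and $Z_2=z+Z_1$, with $c$ so small that $Z_2-Z_1\subset\C_{K'_\delta}+\frac\e2e_n$. By \eqref{layer},
\begin{equation}\label{Wlayer}
J=0\ \hbox{ and }\ W\le C\rho^N\qquad\hbox{on }\{2\rho\le|d|\le9\rho\},\quad t\ge t_1/2 .
\end{equation}
By \eqref{early}, $J=0$ for $t\le t_1$, so $W$ is subcaloric for these times. Consider $(W-C\rho^N)^+$ in the strip $\{|x_n-f_0|<5\rho\}$, extended by zero. It is subcaloric for $t_1/2\le t\le t_1$. Apply the growth lemma at scale $C\rho$, about $\rho^{-b}/C$ times in succession. This shows that $W(\cdot,t_1)\le C\rho^N$ on $\{|d|\le9\rho\}$, over $B'_{R-\delta/2}$.

4. \emph{A test function.} Mollify $F_t$ at scale $c\rho$ at the times $j\e^{2-\beta}$, and interpolate smoothly in time. This gives $\tilde d=x_n-\tilde F(x',t)$ with
$$|\tilde d-d|\le\rho/2,\qquad1\le|D\tilde d|\le C,\qquad|D^2\tilde d|\le C/\rho,\qquad|\tilde d_t|\le C\e^{\beta-1}.$$
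For $C_2$ large, $\zeta=\exp(C_2\tilde d/\rho)$ satisfies $\Delta\zeta\ge c\rho^{-2}$ on $\{|d|\le9\rho\}$. Fix $x_0'\in B'_{R-\delta}$, let $\ell=\e^{\beta/4}$, and put
$$\eta=\exp\big(-t-(1+|x'-x_0'|^2/\ell^2)^{1/2}\big),\qquad\Psi_0=\eta\,\big(1-C_3\rho^2\ell^{-2}\zeta\big).$$
For $C_3$ large and $\e$ small we have $\Psi_0\ge\eta/2$ on $\{|d|\le9\rho\}$, and there
$$
\Delta\Psi_0\le\frac\eta{\ell^2}\Big(C+CC_3\frac\rho\ell-cC_3\Big)\le0,\qquad
\partial_t\Psi_0\le\eta\Big(-\frac12+C\frac\rho\e\,\e^{\beta/2}\Big)\le0 .
$$
Let $\Psi$ be $\Psi_0$, cut off in $3\rho\le|\tilde d|\le8\rho$ and in $\delta/4\le|x'-x_0'|\le\delta/2$. In Lemma~\ref{lem:kato} the first cutoff contributes at most $C\rho^{N-2}$, by \eqref{Wlayer}. The second contributes at most $C\rho^{-2}e^{-c\delta/\ell}$. With step 3 we get
\begin{equation}\label{tiny}
\int J\Psi(\cdot,t)\le C\rho^{N-2}\le\e^{n+1}\qquad\hbox{for }t_1\le t\le T .
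\end{equation}

5. \emph{The new graph.} Fix $t\ge t_1$. Let $S^+$ and $S^-$ be the supports of $\chi(\cdot,t)$ and $1-\chi(\cdot,t)$ over $B'_{R-\delta}$. We claim that
$$y_n-x_n\le h_{K'_\delta}(y'-x')+\e\qquad\hbox{for }x\in S^+,\ y\in S^-.$$
Suppose not, and put $z=y-x$. By $\mathcal P(\e,K',R)$ we have $z_n\le h_{K'}(z')+2\e$. Hence $\delta|z'|<\e$, so \eqref{z} holds, and $|d(x)|\le\e$. The translates of a set of positive measure by a dense set cover almost everything within their reach, so $J=1$ a.e. on $B_{c\e}(x)$. This contradicts \eqref{tiny} with $x_0'=x'$.

The function $\e/2+\inf_{x\in S^+}\big(x_n+h_{K'_\delta}(\cdot-x')\big)$ is the required graph.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:lip}]
Iterate Lemma~\ref{lem:step} with $\e=2^{-j}\e_0$. The losses in $K$ and in $R$ add up to $C\e_0^\gamma$, and the graphs converge to a function $f$. For a given time $t$ we may take $\e_0=C\sqrt t$. This gives (a), after renaming $\gamma$. Now $\mathcal P$ holds for every small $\e$ with $F_t=f(\cdot,t)$, so step 1 gives \eqref{holder}.
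\end{proof}

\section{Local phase dynamics and the intrinsic clock}

Extend $f(\cdot,t)$ to an $(L+1)$-Lipschitz function on $\R^{n-1}$. From now on $d$, $H^\pm$, $w_H$ and $\pi_x$ refer to this graph at the current time. For $|y'|<9/8$ we write $y=(y',f(y',t))$. We keep $b=\beta/10$, and we take $\theta\le\beta$.

A length $r$ is \emph{admissible} at time $t$ if $r\le r_0$ and $r^{2-3b}\le t$. The universal constant $r_0$ is chosen after all the others. All lengths in Sections 4 and 5 are admissible at all times considered. By \eqref{holder}, Lemma~\ref{lem:alt} then applies to $u^\pm$ with $s_0=0$, when $\rho$ is any fixed multiple of such a length.

\begin{lemma}\label{lem:active}
Let $Z^\pm=\{|x'-y'|<\rho,\ 0<\pm d<\rho\}$. At each time, each phase is of one of two types.
\begin{itemize}
\item[(a)] \emph{Negligible:} $u^\pm\le\rho^N$ in $Z^\pm$, and $\int|Du|\,dx_n\le C\rho^N$ on each vertical segment of $Z^\pm$.
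\item[(b)] \emph{Active:} there is $a>0$ such that, in $Z^\pm$,
$$u^\pm\sim aH^\pm,\quad\partial_nu\sim a|\partial_nH^\pm|,\quad|w_u-w_H|\le C|d|^\theta,\quad|u^\pm-aH^\pm|\le C\rho^\theta\sup_{Z^\pm}u^\pm .$$
\end{itemize}
\end{lemma}

\begin{proof}
If $u^\pm\le\rho^N$ in $Q_{C\rho}(y,t)$, the growth lemma and interior estimates give $|Du|\le C\rho^N(|d|/\rho)^\theta/|d|$ in $Z^\pm$. This is (a). Otherwise the second alternative of Lemma~\ref{lem:alt} holds at every point of the graph over $B'_\rho(y')$. By \eqref{expand} with $s=C\rho$, the corresponding constants $a$ agree up to a factor $1+O(\rho^\theta)$. This is (b).
\end{proof}

For a time interval $I$ define
$$m(y',r,t)=u(y+re_n,t)-u(y-re_n,t)+r^N,\qquad\Theta_r(y',I)=\frac1{r^2}\int_Im(y',r,t)\,dt .$$
We call $\Theta_r$ the \emph{clock} at scale $r$. If $m$ kept its initial value, the clock would advance by about one unit in the time $t(x_0,r)$ of Choi and Kim. We have $m\le Cr^\beta$. By Lemmas~\ref{lem:active} and~\ref{lem:H}(a),
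\begin{equation}\label{compare}
\sup_{B_\rho(y)}|u(\cdot,t)|+m(x',r,t)\le C(\rho/\delta)^A\,m(y',\delta,t)\qquad\hbox{if }\delta,\ r,\ |x'-y'|\le\rho .
\end{equation}

\begin{lemma}[Distance estimate]\label{lem:dist}
The oscillation of $f(y',\cdot)$ over $I$ is at most $Cr(1+\Theta_r(y',I))$.
\end{lemma}

\begin{proof}
Suppose that $|f(y',t)-f(y',t_1)|$ first reaches $r$ at $t=t_2$. Between these times $\chi$ changes its value on a ball of radius $cr$. Test \eqref{weak} with a bump function in this ball. By \eqref{compare},
$$cr^n\le Cr^{n+\beta}+Cr^n\Theta_r(y',[t_1,t_2]).$$
So each displacement by $r$ advances the clock by a fixed amount.
\end{proof}

The next lemma is the reason why no restriction on $L$ is needed.

\begin{lemma}[Smaller scales run faster]\label{lem:clock}
There are universal $\Lambda\ge1$ and $\lambda_0\le1/9$ such that
$$\Theta_r(y',I)\ge\Lambda\quad\Longrightarrow\quad\Theta_{\lambda_0r}(y',I)\ge2\,\Theta_r(y',I).$$
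\end{lemma}

\begin{proof}
Put $\delta=\lambda_0r$. By subdividing $I$, it suffices to rule out that $\Theta_r(y',I)=\Lambda$ and $\Theta_\delta(y',I)<4\Lambda$. In that case Lemma~\ref{lem:dist} shows that $f(y',\cdot)$ oscillates by at most some $\ell\sim\Lambda\delta$. We choose $\lambda_0$ after $\Lambda$, so we may assume that $r/2\ell$ is a large integer.

Let $I=[t_1,t_2]$, fix $y=(y',f(y',t_1))$, and put
$$v=\int_Iu\,dt,\qquad G(x)=v(x+2\ell e_n)-v(x-2\ell e_n).$$
By Lemma~\ref{lem:active}, at each time each phase is either increasing in $x_n$ or of size $Cr^N$ near $y$. Hence $G\ge-Cr^N\ge-r\ell$ in $B_{3r}(y)$.

The points $y\pm re_n$ stay in their respective phases, at depth comparable to $r$. So $v(y+re_n)-v(y-re_n)\ge c\Lambda r^2$. This difference is a sum of $r/2\ell$ values of $G$, and thus $\sup_{B_r(y)}G\ge c\Lambda r\ell$.

By \eqref{weak}, $|\Delta v|\le2M+1$. So in $B_{4r}(y)$ the function $v$ is harmonic up to a term whose gradient is at most $Cr$, and $G$ is harmonic up to an error $Cr\ell$. Harnack's inequality gives
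$$G(y)\ge(c\Lambda-C)\,r\ell\ge r\ell$$
for a universal choice of $\Lambda$. On the other hand, \eqref{compare} gives $G(y)\le C(\ell/\delta)^A\delta^2\,\Theta_\delta(y',I)\le C(\Lambda)\delta^2$. The two bounds are incompatible if $\lambda_0$ is small.
\end{proof}

Fix a unit vector $\xi\in\R^{n-1}$, and write
$$g=\xi\cdot Df,\qquad w=\xi\cdot w_u,\qquad\bar w=\xi\cdot w_H=\int g\,d\pi_x .$$

\begin{lemma}[Energy inequality]\label{lem:energy}
Let $\nu$ be a finite positive measure on $\R$ with compact support, and put
$$\Phi(s)=\int(s-k)^+d\nu(k),\qquad\W=\int(-\xi\cdot D_{x'}u-k\,\partial_nu)^+d\nu(k).$$
Thus $\W=\partial_nu\,\Phi(w)$ where $\partial_nu>0$. Let $\Psi\ge0$ be smooth, compactly supported in $x$, and equal to a function $\eta(x')$ near $\Gamma$. Then
$$\Big[\int\W\Psi\,dx+\int\Phi(g)\eta\,dx'\Big]_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\W(\Psi_t+\Delta\Psi).$$
If $\nu$ has a bounded density, one may add $\iint_{\{\partial_nu>0\}\setminus\Gamma}\partial_nu\,\Phi''(w)|Dw|^2\Psi$ to the left side.
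\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:kato} with $Z_1=\{0\}$ and $Z_2=\{h(\xi,k)\}$, and divide by $h$. Since $|Du|\le C|d|^{\beta-1}$, the functions $W/h$ converge in $L^1_{loc}$, at each time, to $(-\xi\cdot D_{x'}u-k\partial_nu)^+$ as $h\to0$. The function $J$ is the indicator of $\{f(x')<x_n<f(x'+h\xi)-hk\}$. So $J/h$ converges to the measure $(g-k)^+dx'$ on the graph. Integration in $k$ gives the inequality.

For general test functions the same limit shows that the defect in the inequality is a positive measure. Off $\Gamma$ this measure is $(\Delta-\partial_t)\W$. Both $\partial_nu$ and $w\,\partial_nu$ are caloric there. Hence, where $\partial_nu>0$,
$$(\Delta-\partial_t)\big(\partial_nu\,\Phi(w)\big)=\partial_nu\,\Phi''(w)|Dw|^2 .\qedhere$$
\end{proof}

We now show that a bound for the slope at depth $\delta$ passes to the free boundary, once the clock at scale $\delta$ has run long enough.

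\begin{lemma}\label{lem:transfer}
There is a universal $A_1$ with the following property. Let $|k|$ and $\omega$ be universally bounded, let $\e$ be small, and let $\e,\omega\ge\delta^{\theta/3}$. Suppose that for $t\in I=[t_1,t_2]$ and $|x'-y'|\le\delta/\e$,
$$\bar w\le k+\omega\ \hbox{ if }0<|d|\le4\delta,\qquad\bar w\le k\ \hbox{ if }\delta\le|d|\le4\delta .$$
If $\Theta_\delta(y',I)\ge\e^{-A_1}$, then
$$\int_{B'_\delta(y')}\big((g(\cdot,t_2)-k)^+\big)^2dx'\le C\e\omega^2\delta^{n-1}.$$
\end{lemma}

\begin{proof}
1. Classify the phases by Lemma~\ref{lem:active}, with $\rho=\delta/\e\le\delta^{2/3}$. Put $m=m(y',\delta,t)$, $k'=k+C\delta^\theta$ and $\varphi=(w-k')^+$. On a vertical segment of an active phase we have $\varphi\le\omega$ for $|d|\le4\delta$, and $\varphi=0$ for $\delta\le|d|\le4\delta$. By \eqref{pi}, $\varphi\to(g-k')^+$ as $d\to0$, for a.e.\ $x'$. On the part of the segment where $0<|d|<\delta$ we therefore have
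\begin{equation}\label{hardy}
\int\partial_nu\,\varphi^2\le C\delta^2\!\int\partial_nu\,(\partial_n\varphi)^2,\qquad
\big((g-k')^+\big)^2\le\int\frac1{\partial_nu}\ \int\partial_nu\,(\partial_n\varphi)^2 .
\end{equation}
The first inequality follows from $\int\partial_nu\,\varphi^2=-2\int u\varphi\,\partial_n\varphi$ and $|u|\le C|d|\,\partial_nu$. The second is the Cauchy--Schwarz inequality.

2. Let $\nu$ be Lebesgue measure on $[k',k'+\omega]$. Then $\W=\frac12\partial_nu\,\varphi^2$ in an active phase for $|d|\le4\delta$, and $\W\le C|Du|$ everywhere. Let $\eta$ be $\exp(-c_1(1+|x'-y'|^2/\delta^2)^{1/2})$, cut off in $\rho/2\le|x'-y'|\le\rho$. Then
$$|\Delta\eta|\le C\delta^{-2}(c_1\eta+e^{-c_1/2\e}).$$
By mollifying $f$ we find $\vartheta(x,t)$ that equals $1$ for $|d|\le\delta$ and $0$ for $|d|\ge4\delta$, with $|\vartheta_t|+|D^2\vartheta|\le C\delta^{-2}$. Put $\Psi=\eta\vartheta$ and
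$$Y(t)=\int\W\Psi+\frac12\int\big((g-k')^+\big)^2\eta,\qquad\mathcal D(t)=\int_{\rm active}\partial_nu\,|D\varphi|^2\Psi .$$
We apply Lemma~\ref{lem:energy}. In an active phase $\W$ vanishes where $\vartheta$ varies, and the term with $c_1\eta$ is absorbed by \eqref{hardy} if $c_1$ is small. A negligible phase contributes at most $C\delta^{-2}\rho^{N+n-1}\le\delta^{2n}$. Using \eqref{compare} for the remaining term, we obtain, in integrated form,
\begin{equation}\label{ode}
Y'\le-\tfrac12\mathcal D+Ce^{-c/\e}\omega^2\delta^{n-3}m+C\delta^{2n}.
\end{equation}
Also $\int\W\Psi\le C(\omega^2\rho^\beta+\rho^N)\delta^{n-1}\le C\e\omega^2\delta^{n-1}$, and $Y\le C\omega^2\delta^{n-1}$.

3. Suppose that $m>3\rho^N$. Then the larger phase at depth $\delta$ is active, and has size at least $m/3$ there. By Lemma~\ref{lem:pi}(b), $\partial_nu\ge c\e^Am/\delta$ on its vertical segments over $B'_\rho(y')$, except for a set of $x'$ of measure $\e\delta^{n-1}$. On that set we use $g\le k'+\omega$, and elsewhere \eqref{hardy}. Thus
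$$Y\le C\e\omega^2\delta^{n-1}+C\e^{-A}\delta^2m^{-1}\mathcal D .$$
By \eqref{ode}, for large $C'$ the function $\tilde Y=Y-C'\e\omega^2\delta^{n-1}$ satisfies
$$\tilde Y'\le-c\e^A\delta^{-2}m\,\mathbf 1_{\{m>3\rho^N\}}\,\tilde Y+C\delta^{2n}.$$
The times at which $m\le3\rho^N$ contribute at most $1$ to the clock. With $A_1=A+1$, Gronwall's lemma gives $Y(t_2)\le C\e\omega^2\delta^{n-1}$. Finally $(k'-k)^2\le C\e\omega^2$.
\end{proof}

\section{Regularization after the waiting time}

By \eqref{compare} there is a universal $\Lambda_1\ge\Lambda$ such that
\begin{equation}\label{neighbor}
\Theta_r(x',I)\ge\Lambda_1\quad\Longrightarrow\quad\Theta_r(y',I)\ge\Lambda\ \hbox{ for }|y'-x'|\le r .
\end{equation}
In the next statement the base point is translated to $x'=0$.

\begin{proposition}[Decay of oscillation]\label{prop:osc}
There are universal $\lambda,c_0\in(0,1/4)$ with the following property. Suppose that $R^{\theta/4}\le\omega\le L+1$, that $\Theta_R(0,I)\ge\Lambda$, and that for $t\in I$
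\begin{equation}\label{hyp}
|g-p|\le\omega\ \hbox{ in }B'_R,\qquad|g-p|\le4\omega(|x'|/R)^{1/2}\ \hbox{ outside }B'_R .
\end{equation}
Then the same hypotheses hold with $\lambda R$ and $(1-c_0)\omega$ in place of $R$ and $\omega$, for some number $p'$ and some interval $I'\subset I$ with the same right endpoint.
\end{proposition}

\begin{proof}
Let $r=\lambda_0^lR$ and $S=p+\omega$. We will choose a small $\kappa$, then a large $l$, then a large $j_0$, and finally $r_0$. By Lemma~\ref{lem:clock}, $\Theta_r(0,I)\ge2^l\Lambda$. Shorten $I=[t_1,t_0]$ from the left so that $\Theta_r(0,I)=2\Lambda_1$. Let $I'$ be its final part with $\Theta_r(0,I')=\Lambda_1$. By \eqref{pi} and \eqref{hyp},
\begin{equation}\label{tail}
\int(g-S)^+d\pi_x\le C\omega|d|/R\qquad\hbox{for }|x'|,|d|\le R/2,\ t\in I .
\end{equation}

1. \emph{A set of smaller slope persists throughout $I$.} Let $\eta(x')$ be a standard bump function in $B'_r$ with $\int\eta=1$. Replacing $\xi,p$ by $-\xi,-p$ if necessary, we may assume that $\{g(\cdot,t_1)\le p\}$ has $\eta$-measure at least $1/2$. We claim that
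\begin{equation}\label{persist}
\{g(\cdot,t)\le S-\kappa\omega\}\ \hbox{ has $\eta$-measure at least $1/5$, for all }t\in I .
\end{equation}

By Lemma~\ref{lem:dist}, the graph over $B'_r$ stays in a fixed horizontal slab of width $Cr$. Let $\Psi=\eta(x')\vartheta(x_n)$, where $\vartheta$ is a cutoff at scale $r$ that equals $1$ near this slab. Classify the phases by Lemma~\ref{lem:active} with $\rho=Cr$, so large that the two boxes cover the support of $\Psi$.

Put $S'=S+\kappa\omega$. Choose $\nu$, of mass $4/(\kappa\omega)$, so that
$$\Phi(s)=\log^+\frac\omega{S'-s}\qquad\hbox{for }s\le S'-\kappa\omega/4 .$$
If $l$ is large, depending on $\kappa$, then \eqref{tail} gives $S'-\bar w\ge\kappa\omega/2$ for $|x'|,|d|\le C\rho$. In an active phase $|w-\bar w|\le Cr^\theta\le\kappa\omega/4$. The function $S'-\bar w$ is a quotient of positive harmonic functions. So Harnack's inequality along chains of balls gives, in each active phase, a number $q(t)\in[0,\log(2/\kappa)]$ with
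$$|\Phi(w)-q(t)|\le C(1+\log(\rho/|d|)).$$
Here $C$ does not depend on $\kappa$. Let $m=m(0,r,t)$. Since $\partial_nu\le Cm(|d|/\rho)^\theta/|d|$, integration over this phase gives
$$\Big|\int\partial_nu\,(\Phi(w)-q)\,\Delta\Psi\Big|\le Cm/r^2 .$$
Next, $\partial_n\Psi$ is supported away from the graph, where $H^\pm$ is harmonic. Hence
$$q\,\Big|\int\partial_nu^\pm\,\Delta\Psi\Big|=q\,\Big|\int(u^\pm-aH^\pm)\,\Delta\partial_n\Psi\Big|\le Cq\,r^\theta m/r^2\le m/r^2 .$$
A negligible phase contributes at most $Cr^{N-2}/(\kappa\omega)\le1$ to $\int\W\Delta\Psi$. Also $\int\W\Psi\le1$ if $r_0$ is small. Lemma~\ref{lem:energy} now gives
$$\int\Phi(g(\cdot,t))\,\eta\le\tfrac12\log\tfrac1\kappa+C\le\tfrac23\log\tfrac1\kappa$$
for a universal $\kappa\le2^{-6}$. So $\Phi(g)\le\frac56\log\frac1\kappa$ on a set of $\eta$-measure at least $1/5$. On this set $S'-g\ge\kappa^{5/6}\omega\ge2\kappa\omega$, which proves \eqref{persist}.

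2. \emph{Gain in the interior.} Let $|x'|\le r$ and $|d|\le r$. By \eqref{pi}, the set in \eqref{persist} has $\pi_x$-measure at least $c|d|/r$. Together with \eqref{tail} this gives, for $l$ large,
\begin{equation}\label{gain}
\bar w\le S-c\kappa\omega\frac{|d|}r+C\omega\frac{|d|}R\le S-c_1\omega\frac{|d|}r\qquad\hbox{for }t\in I .
\end{equation}
The constant $c_1$ does not depend on $l$.

3. \emph{Nested time intervals.} Fix $y'\in B'_{r/2}$ and $t\in I'$, and let $\delta_j=\lambda_0^jr$. By \eqref{neighbor} and Lemma~\ref{lem:clock}, $\Theta_{\delta_j}(y',[t_1,t])\ge2^j\Lambda$. So we can define $\tau_j\in[t_1,t)$ by
$$\Theta_{\delta_j}(y',[\tau_j,t])=(3/2)^j\Lambda .$$
By Lemma~\ref{lem:clock} again, $\Theta_{\delta_j}(y',[\tau_{j+1},t])\le\max(\Lambda,\frac12(3/2)^{j+1}\Lambda)$. Hence for $j\ge1$ we have $\tau_j<\tau_{j+1}$ and
\begin{equation}\label{window}
\Theta_{\delta_j}(y',[\tau_j,\tau_{j+1}])\ge\tfrac14(3/2)^j\Lambda .
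\end{equation}
Let $\e_j=\lambda_0^{aj}$, where $0<a\le\theta/3$ is small and universal. By \eqref{compare} and \eqref{window}, for large $j$,
\begin{equation}\label{enough}
\Theta_{\delta_j}(z',[\tau_j,\tau_{j+1}])\ge c\,\e_j^A(3/2)^j\ge\e_j^{-A_1}\qquad\hbox{if }|z'-y'|\le2\delta_j/\e_j .
\end{equation}

4. \emph{Descent to the free boundary.} Put $\omega_*=c_1\lambda_0^{j_0}\omega$. We construct an increasing sequence $k_j\le S-\omega_*/2$, $j\ge j_0$, such that
\begin{equation}\label{descent}
\bar w\le k_j\quad\hbox{for }|x'-y'|\le3\delta_j/\e_j,\quad\delta_j\le|d|\le4\delta_j,\quad\hbox{at all times in }[\tau_j,t].
\end{equation}
We take $j_0$ so large that $3\delta_j/\e_j\le r/2$. Then \eqref{gain} gives \eqref{descent} for $j=j_0$, with $k_{j_0}=S-\omega_*$.

Assume \eqref{descent} for $j$. By \eqref{gain}, $\bar w\le S\le k_j+\omega_*$ at all smaller depths. Also $\omega_*\ge R^{\theta/3}$ if $r_0$ is small. By \eqref{enough}, Lemma~\ref{lem:transfer} applies at every center $z'$ with $|z'-y'|\le2\delta_j/\e_j$, on $[\tau_j,t']$ for every $t'\in[\tau_{j+1},t]$. So at these times the set $\{g>k_j+\e_j^{1/4}\omega_*\}$ fills at most a fraction $C\e_j^{1/2}$ of each ball $B'_{\delta_j}(z')$.

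Let $x$ be a point of the region \eqref{descent} for $j+1$. Then $|x'-y'|\le\delta_j/\e_j$. By \eqref{pi}, the part of the above set in $B'_{\delta_j/\e_j}(x')$ has $\pi_x$-measure at most $C\e_j^{\theta/2}$. The complement of this ball has $\pi_x$-measure at most $C\e_j$. With \eqref{tail} we get
$$\bar w(x)\le k_j+C\e_j^{\theta/4}\omega_*+C\omega\delta_j/R=:k_{j+1}.$$
The increments add up to at most
$$\big(C\e_{j_0}^{\theta/4}+Cc_1^{-1}\lambda_0^l\big)\,\omega_*\le\omega_*/2$$
if $l$ and $j_0$ are large. This closes the induction.

5. Let $j\to\infty$ in \eqref{descent}. At Lebesgue points we obtain $g\le S-\omega_*/2$ in $B'_{r/2}\times I'$. Take $p'=p-\omega_*/4$, $c_0=c_1\lambda_0^{j_0}/4$ and $\lambda=\lambda_0^{l+1}$. Then the first bound of \eqref{hyp} holds in $B'_{\lambda R}$, and the second follows from the old bounds because $\lambda,c_0<1/4$. Lemma~\ref{lem:clock} gives $\Theta_{\lambda R}(0,I')\ge\Lambda$. Finally $(1-c_0)\omega\ge(\lambda R)^{\theta/4}$ for $l$ large.
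\end{proof}

\begin{corollary}\label{cor:holder}
There is a universal $\gamma>0$ such that, if $\Theta_R(x_0',[t_1,t_0])\ge\Lambda_1$ for an admissible $R$, then
$$|Df(x',t_0)-Df(y',t_0)|\le C(|x'-y'|/R)^\gamma\qquad\hbox{for }x',y'\in B'_R(x_0').$$
\end{corollary}

\begin{proof}
By \eqref{neighbor}, Proposition~\ref{prop:osc} can be iterated at each point of $B'_R(x_0')$ and for each $\xi$, starting from $p=0$ and $\omega=L+1$.
\end{proof}

We call a phase \emph{nontrivial at time $t$} if $u^\pm\not\equiv0$ in $U_1\times[0,t)$. By the strong maximum principle, $u^\pm(\cdot,t)$ is then positive on its side of the graph.

\begin{proof}[Proof of Theorem~\ref{thm:main}(b) and (c)]
1. Suppose that $\Theta_R(x',[t_1,t_0])>\Lambda_1$ for an admissible $R$. This remains true when $t_0$ is slightly varied. So near $(x',t_0)$ the gradient $Df$ is H\"older continuous in space, uniformly in time. By \eqref{holder}, $f$ is H\"older continuous in time with an exponent larger than $1/2$. By interpolation, $Df$ is also H\"older continuous in time.

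In such a domain, a caloric function that vanishes on the lateral boundary has a H\"older continuous gradient up to the boundary, and Hopf's lemma holds \cite{L}. Equation \eqref{weak} now reads
$$f_t=-(1+|Df|^2)^{1/2}\,(|Du^+|-|Du^-|).$$
So $f$ is $C^{1,\gamma}$ in space and time, after decreasing $\gamma$. The term $R^N$ in $m$ contributes less than $1$ to the clock, so some phase is nontrivial at time $t_0$. Its flux is positive by Hopf's lemma. Thus $(x',t_0)$ is regular.

2. If $(x',t_0)$ is not regular, step 1 shows that
\begin{equation}\label{singular}
\limsup_{R\to0}\Theta_R(x',[t_1,t_0])\le\Lambda_1\qquad\hbox{for every }t_1\in(0,t_0).
\end{equation}
By Lemma~\ref{lem:dist}, $f(x',\cdot)$ is then constant on $[0,t_0]$. No point $(x',t)$ with $t<t_0$ is regular, because a positive flux would give $\Theta_R\ge c/R$. So (b) holds, with $t_*(x')$ the supremum of the non-regular times, or $0$ if there are none.

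3. Suppose that $t_*(x')>0$, and let $x=(x',f_0(x'))$. Up to time $t_*$, the two fixed vertical cones of slope $L+1$ with vertex $x$ lie locally in the two phases. By Lemma~\ref{lem:BH} and the choice of $N$, a nontrivial phase satisfies $u^\pm(x\pm se_n,t)\ge c(t)s^{N-1}$. So it is active at all small scales, and it is comparable to $H^\pm=H^\pm_t$ along the vertical. Fatou's lemma and \eqref{singular} give
\begin{equation}\label{quadratic}
\liminf_{s\to0}\ s^{-2}\sum_{\rm nontrivial}H_t^\pm(x\pm se_n)<\infty\qquad\hbox{for a.e. }t<t_*(x').
\end{equation}
If $f(\cdot,t)$ is differentiable at $x'$, then $H_t^\pm(x\pm se_n)\ge cs^{3/2}$, by comparison in a cone close to a half-space. By the theorems of Rademacher and Fubini, for a.e.\ $x'$ this is the case for a.e.\ $t$. If $u_0\not\equiv0$ in $U_1$, the sum in \eqref{quadratic} is not empty. This proves (c).
\end{proof}

\begin{remark}
At a regular point $u^\pm$ is also $C^1$ in time up to $\Gamma$. Let $q$ be the value of $f_t$ at the point, and consider the difference quotients of $u^\pm$ in the space-time direction $(qe_n,1)$. They are caloric and locally bounded in $L^1$, since $|u_t|\le C|d|^{\gamma-1}$. Their boundary values are $O(s^\gamma)$ within distance $s$ of the point. Hence $u_t+q\partial_nu\to0$ there. So the solution is classical, and where both fluxes are positive it is $C^\infty$ by Koch's theorem \cite{Ko}.
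\end{remark}

\section{The sharp range of immediate regularization}

We use that $\alpha(K_\kappa)\to\alpha(K)$ as $\kappa\to0$. The case $\alpha(K)=2$ needs the following observation. Let $\C=\C_{K'}$, and let $H_\C$ be its positive homogeneous harmonic function.

\begin{lemma}\label{lem:cone}
Let $v\ge0$ be harmonic in $\C\cap B_s$ and continuous up to $\partial\C$. Put $q(s)=\inf_{\C\cap B_s}v/H_\C$. Suppose that $v\ge c_1v(se_n/2)$ on $\partial\C\cap B_{c_1s}(y)$ for some $y\in\partial\C\cap B_{s/2}$. Then $q(s/2)\ge(1+c)q(s)$, with $c=c(c_1,n,L)>0$.
\end{lemma}

\begin{proof}
The harmonic function $v-q(s)H_\C$ is nonnegative in $\C\cap B_s$. On the given part of the boundary it is at least $c_1q(s)H_\C(se_n/2)$. By the Harnack and boundary Harnack inequalities it is at least $c\,q(s)H_\C$ in $\C\cap B_{s/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $\alpha(K)\le2$]
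Suppose that $t_*>0$ at some point of $\Gamma_0$, which we translate to the origin. Given $\kappa>0$, we have $Df(\cdot,t)\in K':=K_\kappa$ near $0$ for all small $t$. If $\alpha(K)<2$, then Lemma~\ref{lem:H}(a) contradicts \eqref{quadratic}. So let $\alpha(K)=2$. Then $K$ has positive diameter.

1. Suppose that both phases are nontrivial at all positive times. Choose a unit vector $z'$ with $h_K(z')+h_K(-z')=\operatorname{diam}K$. Over the point $sz'$, the cones $\C_{K'}$ and $-\C_{K'}$ are separated by a vertical gap of length at least $s\operatorname{diam}K$. The graph of $f(\cdot,t)$ passes through this gap, so it misses one of its ends by at least half that length.

By Harnack's inequality, at every small scale Lemma~\ref{lem:cone} applies to $H_t^+$ in $\C_{K'}$ or to $H_t^-$ in $-\C_{K'}$. The constant $c_1$ does not depend on $\kappa$. For the other phase, $q$ at least does not decrease when $s$ is halved. Hence
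$$H_t^+(se_n)\,H_t^-(-se_n)\ge c\,s^{2\alpha(K')-c_K},$$
where $c_K>0$ does not depend on $\kappa$. For small $\kappa$ the exponent is less than $4$, which contradicts \eqref{quadratic}.

2. Otherwise we may assume that $u\ge0$ in $U_1\times[0,t_2]$ for some $t_2<t_*$. By Lemma~\ref{lem:speed} the liquid does not recede, so it contains $\C_K$ near $0$. Let $v=\int_{t_2/2}^{t_2}u\,dt$. Near the origin we have $v\ge0$ and $|\Delta v|\le C$. Moreover $v\ge cH_{\C_K}$ by Lemma~\ref{lem:BH}, and $v\le C|x|^2$ by \eqref{singular} and \eqref{compare}. In $\C_K$, $\Delta v=u(\cdot,t_2)-u(\cdot,t_2/2)$ tends to $0$ at the origin.

So a subsequence of $s^{-2}v(sx)$, $s\to0$, converges to a function $v_\infty$ that satisfies the same four bounds and is harmonic in $\C_K$. Let $y$ be a point where the largest ball in $\C_K$ centered at $e_n$ touches $\partial\C_K$, and let $e$ be the inner normal there. Since $\C_K$ is not a half-space, $y\ne0$. Hopf's lemma and Harnack's inequality give, for small $\rho$,
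$$c\rho\le v_\infty(y+\rho e)\le C\big(v_\infty(y)+\rho^2\big).$$
Hence $v_\infty(y)\ge c$. By the gradient estimate, $v_\infty\ge c$ in $B_c(y)$. The same holds for every rescaling of $v_\infty$, so Lemma~\ref{lem:cone} applies at every scale. Then $q(s)\to\infty$ as $s\to0$, which contradicts $v_\infty\le C|x|^2$.
\end{proof}

The remaining statements rest on a Harnack inequality up to $t=0$. It extends the forward and backward Harnack inequalities of \cite{CK2} to all $L$. Assume (I-c), fix $x_0\in\Gamma_0\cap U_1$, and put
$$\mu_\pm(s)=a_\pm H_0^\pm(x_0\pm se_n),\qquad\mu=\mu_++\mu_- .$$

\begin{lemma}\label{lem:harnack}
There are universal $s_0,c,\theta>0$ with the following property. Let $t\le T$ and $0\le\rho\le s_0$, and suppose that
$$\sum_{s=4^{-j}s_0\ge\rho}\big(t\mu(s)/s^2\big)^{\theta/2}\le c .$$
Then for these $s$, and at all times in $[0,t]$,
$$|f-f_0|\le C(t\mu(s))^{1/2}\ \hbox{ in }B'_{cs}(x_0'),\qquad u^\pm(x_0\pm se_n/2)\sim\mu_\pm(s).$$
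\end{lemma}

\begin{proof}
Let $\ell_s=C_1(t\mu(s))^{1/2}$, which is increasing in $s$. We prove by induction on $j$ that in $B_s(x_0)\times[0,t]$ the free boundary stays within vertical distance $\ell_s$ of $\Gamma_0$, and
\begin{equation}\label{sandwich}
k_s^{-1}a_\pm H_0^\pm(x\mp\ell_se_n)\le u^\pm\le k_sa_\pm H_0^\pm(x\pm\ell_se_n),\qquad M\le k_s\le2k_{s_0}.
\end{equation}
We treat $u^+$.

1. For $s=s_0$ the distance bound holds in $B_{2s_0}(x_0)$, by (I-c) and Lemma~\ref{lem:speed}. The function $(u^+-Ma_+H_0^+(\cdot+\ell_se_n))^+$ is subcaloric and at most $Ma_+$. It vanishes at $t=0$ and below the shifted graph. Compare it with a stationary harmonic function and use the boundary Harnack principle. This gives the upper bound in \eqref{sandwich}.

For the lower bound, note that $u^+\ge ca_+$ at all times on a fixed interior ball. Compare $u^+$ with the harmonic function in $B_{2s_0}(x_0)\cap\{x_n>f_0+\ell_s\}$, minus this ball, that is a small multiple of $a_+$ on the ball and zero on the rest of the boundary. The resulting $k_{s_0}$ is universal.

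2. Assume \eqref{sandwich} for $s$. Then $|u|\le C\mu(s)$ in $B_s(x_0)$. If $C_1$ is large, Lemma~\ref{lem:speed} bounds the displacement in $B_{s/2}(x_0)$ by $\ell_{s/4}$. Consider
$$\big(u^+-k_sa_+H_0^+(\cdot+\ell_{s/4}e_n)\big)^+\quad\hbox{and}\quad\big(k_s^{-1}a_+H_0^+(\cdot-\ell_{s/4}e_n)-u^+\big)^+ .$$
Both are subcaloric in $B_{s/2}(x_0)\times(0,t]$. They vanish at time $0$ and below the respective shifted graphs. By \eqref{sandwich} and Lemma~\ref{lem:H}(a) they are at most $C(\ell_s/s)^\theta\mu_+(s)$. The comparison used for the upper bound in step 1 gives \eqref{sandwich} for $s/4$, with
$$k_{s/4}=k_s\big(1+C(\ell_s/s)^\theta\big).$$
By hypothesis, the product of these factors is at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp} for $\alpha(K)>2$]
Let $f_0=h_K$ and $u_0=H_{\C_K}$, extended by zero. Solve the Cauchy--Dirichlet problem in a ball containing $U_2$, with lateral data $u_0$. Then (I-a)--(I-c) hold for some $M$, with $a_-=0$. At $x_0=0$ we have $\mu(s)=s^{\alpha(K)}$. So Lemma~\ref{lem:harnack} applies with $\rho=0$ for small $t$, and near the origin
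$$|f(x',t)-h_K(x')|\le Ct^{1/2}|x'|^{\alpha(K)/2}=o(|x'|).$$
Since $h_K$ is not linear, the corner persists.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:est}]
Constants may now depend on $K$. Fix $\kappa>0$ with $\alpha:=\alpha(K_\kappa)<2$, and choose $T_1$ so that $Df\in K_\kappa$ for $t\le T_1$.

1. We have $\tau\sim r^2/\mu(r)$. By Lemma~\ref{lem:H}(a), $\tau\mu(s)/s^2\le C(r/s)^{2-\alpha}$ for $s\ge r$. So Lemma~\ref{lem:harnack} applies with $t=\tau$ and $\rho=Cr$. This gives the bound on $|f(x',t)-f_0(x_0')|$. It also shows that, for $t\le\tau$, $u^\pm\sim\mu_\pm(r)$ at a point of depth comparable to $r$.

2. Since $\tau\ge cr^{2-\beta}$, the length $r$ is admissible for $t\ge\tau/4$. If $a_\pm>0$, apply Lemma~\ref{lem:alt} to $u^\pm/a_\pm$. Its first alternative fails, because $\mu_\pm(r)/a_\pm\ge cr^2$. As in Lemma~\ref{lem:active}(b), within any fixed multiple of $r$ from $x_0$ we get
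\begin{equation}\label{final}
u^\pm\sim\mu_\pm(r)H_t^\pm,\qquad|Du^\pm|\sim\mu_\pm(r)|DH_t^\pm|\qquad\hbox{for }\tau/4\le t\le\tau .
\end{equation}
Here $H_t^\pm$ is normalized to be $1$ at depth $r$ over $x_0'$.

3. By \eqref{final} and Lemma~\ref{lem:H}(a), $m(x',\lambda r,t)\ge c\lambda^\alpha\mu(r)$ for $|x'-x_0'|\le Cr$. Therefore
$$\Theta_{\lambda r}(x',[\tau/4,\tau/2])\ge c\lambda^{\alpha-2}\ge\Lambda_1$$
for a fixed small $\lambda$. Corollary~\ref{cor:holder} gives the H\"older estimate for $Df(\cdot,t)$ in $B'_{Cr}(x_0')$, for $\tau/2\le t\le\tau$. The boundary gradient estimate and Hopf's lemma in $C^{1,\gamma}$ domains then give $|DH_t^\pm|\sim1/r$. The estimate for $|Du^\pm|$ follows from \eqref{final}.
\end{proof}

\end{document}
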